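\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title{Torsion-free Boone--Higman embeddings via labeled groups of tree automorphisms}
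\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group embeds in a finitely presented torsion-free simple group if and only if it is torsion-free and has solvable word problem. More generally, every finitely generated group $H$ with solvable word problem embeds in a finitely presented simple group that has an element of prime order $p$ only if $H$ has one. Our simple groups act on trees. They are built from self-reproducing labels, resembling those of the labeled braided Higman--Thompson groups.
\end{abstract}

\maketitle

\section{Introduction}

The Boone--Higman conjecture, which goes back to \cite{BH74}, asserts that every finitely generated group with solvable word problem embeds in a finitely presented simple group. After many partial results, surveyed in \cite{BBMZ}, it was recently proved by OpenAI \cite{OAI26a}. The statement gives no control over torsion. In fact the standard targets for such embeddings, the commutator subgroups of R\"over--Nekrashevych groups \cite{Rov99,Nek18} and the twisted Brin--Thompson groups \cite{BZ22}, contain every finite group. By contrast, Higman's embedding into a finitely presented group \cite{Hig61} can be carried out without creating any new torsion \cite{Chi14}.

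Finitely presented torsion-free simple groups are scarce. The first were the lattices in products of trees found by Burger and Mozes \cite{BM00}. More recently, Titz Mite and Witzel \cite{TMW} found lattices in irreducible two-dimensional buildings, and Hyde and Lodha \cite{HL} found groups of homeomorphisms of the line. The groups in the first two families have cohomological dimension two, and those in the third are left-orderable. So none of them contains the Hantzsche--Wendt group, or a finite index subgroup of $\mathrm{SL}_3(\BZ)$. This leaves open the torsion-free form of the Boone--Higman problem.

\begin{ques*}
Does every finitely generated torsion-free group with solvable word problem embed in a finitely presented torsion-free simple group?
\end{ques*}

We show that the answer is yes, and that torsion can be controlled one prime at a time.

\begin{thm*}[\ref{thm-main}]
Let $H$ be a finitely generated group with solvable word problem. Then $H$ embeds in an infinite finitely presented simple group $\Gamma$ such that, for every prime $p$, the group $\Gamma$ has an element of order $p$ only if $H$ does. If $H$ is finitely presented and perfect, we can also arrange that $H$ is a quasi-retract of $\Gamma$.
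\end{thm*}

\begin{cor*}[\ref{cor-tf}]
A finitely generated group embeds in a finitely presented torsion-free simple group if and only if it is torsion-free and has solvable word problem.
\end{cor*}

The theorem also determines which primes can occur as orders of elements.

\begin{cor*}[\ref{cor-primes}]
A set of primes is the set of prime orders of elements of some infinite finitely presented simple group if and only if it is recursively enumerable.
\end{cor*}

Our construction has parallels with the work of Skipper and Wu \cite{SW} on the labeled braided Higman--Thompson groups of Aroca and Cumplido \cite{AC22}. In these groups each strand carries a label. When a strand splits, its label acts on the new strands and is also copied onto them. Skipper and Wu show that the label group alone then decides the finiteness properties. For one direction they observe that reading off the label on a fixed strand is a quasi-retraction.

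Braiding removes the torsion from Thompson's groups, but it destroys simplicity. We use labels with a similar copying rule, and place the labels on the half-trees of a tree of infinite valence. The result is a simple group which is finitely presented if and only if its label groups are (Theorem \ref{thm-tree}). The tree does the work of the Stein space of \cite{SW}. Several other ideas enter here. Generating an iterated wreath product by rooted and self-reproducing copies of perfect groups is due to P.~M.~Neumann \cite{Neu86} and Segal \cite{Seg01}. Deducing finite presentability from contraction follows R\"over \cite{Rov99} and Nekrashevych \cite{Nek18}. The simplicity argument is in the tradition of Tits \cite{Tit70}, and related finitely generated groups were studied by Le Boudec \cite{LB16}.

This construction needs as input a finitely presented permutation group with finitely many orbits on pairs and finitely generated point stabilizers, as in Zaremsky's criterion for twisted Brin--Thompson groups \cite{Zar}. It must contain $H$ and have no new torsion. We obtain it from the mapping torus of a group whose presentation refers to its own word problem. We associate the general plan of a self-referential embedding followed by a mapping torus with \cite{OAI26a,OAI26b} and claim no priority for it. No result of those papers is used. Finally, the point stabilizers have to be made perfect. For this we use an analogue of the labeled braid group $H^k\rtimes B_k$, with the braid group replaced by a perfect Bieberbach group.

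\subsection*{Outline of paper}
Section \ref{sec-tools} collects the embedding tools we need. In Section \ref{sec-tree} we define the labeled groups of tree automorphisms, prove that they are simple, and decide when they are finitely presented. Section \ref{sec-2trans}, which is independent of Section \ref{sec-tree}, embeds $H$ in a finitely presented doubly transitive group. The two constructions are combined in Section \ref{sec-main}.

\subsection*{Notation and convention}
We write $[x,y]=xyx^{-1}y^{-1}$. The free group on $X$ is $F(X)$, and $\ncl{R}$ is the normal closure of $R$. Words need not be reduced. We use $|\cdot|$ both for the length of a word and for word length in a group. Actions are on the left unless stated otherwise, and $P_\alpha$ is the stabilizer of $\alpha$ in $P$. The wreath product $C\wr_A P=(\bigoplus_A C)\rtimes P$ is the restricted one. Throughout, $\varpi$ is a set of primes, and a group is \emph{$\varpi$-free} if it has no element whose order lies in $\varpi$.

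\section{Embedding tools}\label{sec-tools}

We use the normal form theorems for amalgams and HNN extensions freely; see \cite[Chapter IV]{LS77}.

\subsection{Known results}
An element of finite order in an amalgam or HNN extension is conjugate into a vertex group. This gives the last two cases of the following lemma, and the others are immediate.

\begin{lem}\label{lem-free}
The class of $\varpi$-free groups is closed under subgroups, extensions, unrestricted direct products, direct limits, amalgamated products and HNN extensions.
\end{lem}

A finitely generated subgroup $L$ of a finitely generated group $K$ is \emph{undistorted} if $|g|_L\leq \kappa|g|_K$ for some constant $\kappa$ and all $g\in L$. If $K$ also has solvable word problem, a finite search decides membership in $L$ and rewrites elements of $L$ in its generators.

\begin{thm}[Ol'shanskii--Sapir \cite{OS01}; see also \cite{Wag}]\label{thm-OS}
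Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
\end{thm}

\begin{thm}[Rips \cite{Rip82}]\label{thm-Rips}
Every finitely presented group is the quotient of a torsion-free hyperbolic group by a finitely generated normal subgroup.
\end{thm}

\begin{thm}[{Bridson--Howie--Miller--Short \cite[Theorem A]{BHMS13}}]\label{thm-VSP}
Let $E_1,\dots,E_k$ be finitely presented groups. A subgroup of $E_1\times\dots\times E_k$ is finitely presented if its projection to $E_i\times E_j$ has finite index for all $i\neq j$.
\end{thm}

We also use Kleene's recursion theorem \cite[Chapter 11]{Rog67}. Let $W_e$ be the set enumerated by the program with index $e$. If $W(e)$ is a set that can be enumerated uniformly in $e$, then $W_e=W(e)$ for some $e$.

\subsection{Reading labels in a wreath product}
The next lemma is a version of the embedding of B.~H.~Neumann and H.~Neumann \cite{NN59}. The length estimate comes from reading the label at a single point.

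\begin{lem}\label{lem-univ}
Let $L_1,L_2,\dots$ be groups with nonempty finite generating sets consisting of elements of infinite order. Suppose that one algorithm, given $i$, lists the generators of $L_i$ and solves its word problem. Then there are a $3$-generated group $L$ with solvable word problem and embeddings $\iota_{i,\lambda}\colon L_i\to L$, computable from the integers $i,\lambda\geq1$, such that
\[
\lambda\,|g|\leq|\iota_{i,\lambda}(g)|\qquad\text{for all } g\in L_i .
\]
If every $L_i$ is $\varpi$-free, then so is $L$.
\end{lem}

\begin{proof}
We first subdivide the generators. Let $L_{i,\lambda}$ be the free product of $L_i$ with the free group on letters $x_{(j)}$, where $x$ is a generator of $L_i$ and $0<j<\lambda$. Put $x_{(0)}=1$ and $x_{(\lambda)}=x$. We generate $L_{i,\lambda}$ by the elements $x_{(j-1)}^{-1}x_{(j)}$ with $1\leq j\leq\lambda$, all of which have infinite order.

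The resulting Cayley graph contains a copy $\Theta$ of the Cayley graph of $L_i$ with each edge cut into $\lambda$ pieces, and it is the union of the translates of $\Theta$. The incidence graph between vertices and translates of $\Theta$ is a tree. Indeed, it is the Bass--Serre tree of the splitting of $L_{i,\lambda}$ with two vertex groups, $L_i$ and the trivial group, joined by one edge for $1$ and one edge for each new letter. Hence $\Theta$ is isometrically embedded, and $g\in L_i$ has length $\lambda|g|$ in $L_{i,\lambda}$.

Let $U=\bigoplus_{i,\lambda}L_{i,\lambda}$, and list the generators of all the summands as $u_1,u_2,\dots$. Let $s$ be the permutation $(m,n)\mapsto(m+1,n)$ of $\BZ^2$. Let $z$ send $(0,n)$ to $(0,n+1)$ and fix all other points. Then $\langle s,z\rangle\cong\BZ\wr\BZ$. Define $f\colon\BZ^2\to U$ by $f(2^j,n)=u_j$ for $j\geq1$ and $n\geq0$, and by $f=1$ elsewhere. Set
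\[
L=\langle f,s,z\rangle\leq U^{\BZ^2}\rtimes\langle s,z\rangle .
\]
The claim about torsion follows from Lemma \ref{lem-free}. We call the values of the $U^{\BZ^2}$-component of an element its labels.

If $f'=s^{-2^j}fs^{2^j}$, then $[f',z]$ has label $u_j$ at the origin and no other nontrivial label. So $L$ contains the copy of $U$ at the origin, and this defines $\iota_{i,\lambda}$. For a word of length $\ell$, the label at a point is a product of at most $\ell$ values of $f^{\pm1}$, taken within distance $\ell$ of that point. Reading the label at the origin and projecting it to $L_{i,\lambda}$ gives the length estimate.

To decide whether a word of length $\ell$ is trivial, we check its image in $\BZ\wr\BZ$ and then its labels at the points $(m,n)$. For $|n|>\ell$ the label depends only on $m$ and the sign of $n$. For $m<-\ell$ it is trivial. For $m>5\ell$ the interval $[m-\ell,m+\ell]$ misses $0$ and contains at most one power $2^j$. The label is then trivial or of the form $u_j^k$, where $k$ depends only on $2^j-m$ and on whether $n\geq0$. Since every $u_j$ has infinite order, these labels are all trivial exactly when finitely many computable integers $k$ vanish. Finitely many labels remain, and we check them in $U$.
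\end{proof}

\section{Labeled groups of tree automorphisms}\label{sec-tree}

In this section we turn a permutation group, together with some label groups, into a simple group.

\subsection{The groups}

\begin{defn}\label{defn-system}
A \emph{labeling system} consists of a finitely presented group $P$ acting faithfully and transitively on an infinite set $A$, a point $o\in A$, and subgroups $Q_1,\dots,Q_s\leq P_o$, called the \emph{label groups}, such that the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item The group $P_o$ has finitely many orbits $O_1,\dots,O_r$ on $A'=A\setminus\{o\}$, and the conjugates of $P_o$ generate $P$.
\item The groups $Q_j$ are finitely generated and perfect, and together they generate $P_o$.
\item There are pairwise distinct points $\alpha_{ij},\beta_{ij}\in O_i$, for $1\leq i\leq r$ and $1\leq j\leq s$, such that for any two of them, $\gamma\neq\gamma'$, the orbit of $\gamma'$ under $P_o\cap P_\gamma$ is infinite.
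\end{enumerate}
\end{defn}

Fix a labeling system and points as in (L3). Let $T_0$ be the rooted tree of finite sequences in $A'$. For $c\in\Aut(T_0)$ and a vertex $v$, the \emph{section} $c|_v\in\Aut(T_0)$ is defined by $c(vw)=c(v)\,c|_v(w)$. The group $P_o$ acts faithfully on $T_0$ by changing the first letter. For $q\in Q_j$ we define the \emph{label} $\tilde q\in\Aut(T_0)$ recursively by
\begin{equation}\label{eq-expand}
\tilde q(\alpha_{ij}w)=\alpha_{ij}\,\tilde q(w),\qquad \tilde q(\beta_{ij}w)=\beta_{ij}\,q(w)\qquad(1\leq i\leq r),
\end{equation}
with all other vertices fixed. The index $j$ is understood to be part of the notation $\tilde q$.

Thus a label is copied onto the subtrees at the $\alpha_{ij}$ and acts on the subtrees at the $\beta_{ij}$. This resembles the expansion rule of \cite{AC22,SW}. Labels with different indices $j$ have disjoint supports, and $q$ is the section of $\tilde q$ at $\beta_{1j}$. So the labels generate a copy of
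\[
\Pi=Q_1\times\dots\times Q_s .
\]
Let $C=\langle P_o,\Pi\rangle\leq\Aut(T_0)$. By (L2), this group is finitely generated and perfect.

\begin{lem}\label{lem-wreath}
Taking sections at the first level identifies $C$ with $C\wr_{A'}P_o$.
\end{lem}

\begin{proof}
The generators of $C$ lie in $C\wr_{A'}P_o$, which gives one inclusion.

For the other, fix $j$, let $Z=\{\alpha_{ij},\beta_{ij}:1\leq i\leq r\}$, and let $\gamma\in Z$. By (L3), for each $\gamma'\in Z\setminus\{\gamma\}$ there is $p\in P_o\cap P_\gamma$ with $\gamma'\notin pZ$. So we can choose $p_1,\dots,p_l\in P_o\cap P_\gamma$ with $p_1Z\cap\dots\cap p_lZ=\{\gamma\}$. Given $q_1,\dots,q_l\in Q_j$, let $q$ be their left-normed commutator. The left-normed commutator of the elements $p_n\tilde q_np_n^{-1}$ is supported below $\gamma$, and its section at $\gamma$ is $\tilde q|_\gamma$. Since $Q_j$ is perfect, such elements $q$ generate it.

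Hence, for every $q\in Q_j$, the group $C$ contains $\tilde q$ placed at $\alpha_{ij}$ and $q$ placed at $\beta_{ij}$. Conjugating by $P_o$, we can place each of these at any point of $A'$. By (L2) the elements $q$ and $\tilde q$ generate $C$ as $j$ varies, so $C$ contains $\bigoplus_{A'}C$.
\end{proof}

Now take two copies $T^+$ and $T^-$ of $T_0$, and join their roots $v^+$ and $v^-$ by an edge. Call the resulting tree $T$. For $c\in C$, let $c^\pm$ act as $c$ on $T^\pm$ and trivially on $T^\mp$.

The components of $T\setminus\{v^+\}$ are copies of $T_0$ indexed by $A$. The copy with index $\alpha\in A'$ is the subtree of $T^+$ at $\alpha$, and the copy with index $o$ is $T^-$. For $p\in P$, let $p^+$ fix $v^+$ and send the vertex $w$ of the copy $\alpha$ to the vertex $w$ of the copy $p\alpha$. Define $p^-$ in the same way at $v^-$. For $p\in P_o$ the two meanings of $p^\pm$ agree.

\begin{defn}
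The \emph{labeled tree group} of the labeling system is
\[
\Gamma=\langle P^+,P^-,\Pi^+,\Pi^-\rangle\leq\Aut(T).
\]
\end{defn}

\subsection{Torsion and simplicity}
Put $V^\pm=\langle P^\pm,C^\mp\rangle$. This group fixes $v^\pm$, and its action on the components of $T\setminus\{v^\pm\}$ identifies it with $C\wr_AP$. By Lemma \ref{lem-wreath}, the stabilizer in $V^\pm$ of the central edge is
\[
C^\mp\times(C\wr_{A'}P_o)^\pm=C^+\times C^- .
\]

\begin{prop}\label{prop-amalgam}
We have $\Gamma=V^+*_{C^+\times C^-}V^-$, with Bass--Serre tree $T$. If $P$ is $\varpi$-free, then so is $\Gamma$.
\end{prop}

\begin{proof}
The amalgam maps onto $\Gamma$, and its Bass--Serre tree maps equivariantly to $T$. The group $V^\pm$ is transitive on the edges at $v^\pm$, with edge stabilizer $C^+\times C^-$. So the map of trees is locally bijective, and hence an isomorphism. An element of the amalgam that acts trivially on $T$ therefore lies in $C^+\times C^-$, and so is trivial.

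Suppose that $P$ is $\varpi$-free and that $c\in C$ satisfies $c^p=1$ with $p\in\varpi$. Then $c$ fixes the first level of $T_0$, and its sections there are again elements of $C$ with trivial $p$-th power. By induction $c$ fixes every level. Thus $C$ is $\varpi$-free, and Lemma \ref{lem-free} applies to $V^\pm$ and then to $\Gamma$.
\end{proof}

\begin{prop}\label{prop-simple}
The group $\Gamma$ is simple.
\end{prop}

\begin{proof}
Let $M$ be a normal subgroup containing an element $g$ that moves a vertex $v$. Choose an edge at $v$ such that neither it nor its image under $g$ lies on the segment from $v$ to $gv$. Let $D$ be the half-tree beyond this edge. Then $gD\cap D=\emptyset$.

Since $\Gamma$ is transitive on edges, we may conjugate and assume that $D=T^\pm$. For $x,y\in C^\pm$, the element $gx^{-1}g^{-1}$ commutes with $C^\pm$, so $[x,y]=[[x,g],y]\in M$. As $C$ is perfect, $M$ contains one of $C^+$ and $C^-$. By Lemma \ref{lem-wreath} each of these contains a conjugate of the other, so $M$ contains both. In particular $M$ contains $\Pi^\pm$ and $P_o^\pm$. By (L1) it contains $P^\pm$, and so $M=\Gamma$.
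\end{proof}

\subsection{Finite presentability of the labels implies that of $\Gamma$}
We do not need $C$, or even $P_o$, to be finitely presented. The reason is that repeated use of \eqref{eq-expand} shortens any relation of $C$ until it disappears.

\begin{prop}\label{prop-fp}
If every $Q_j$ is finitely presented, then so is $\Gamma$.
\end{prop}

\begin{proof}
Let $\Phi=P_o*\Pi$, a finitely generated group that maps onto $C$. Define $\psi\colon\Phi\to\Phi\wr_{A'}P_o$ as follows. It maps $P_o$ identically to the top group. For $q\in Q_j$, it sends $\tilde q$ to the tuple with entries $\tilde q\in\Pi$ at the $\alpha_{ij}$, entries $q\in P_o$ at the $\beta_{ij}$, and trivial entries elsewhere. Thus $\psi$ lifts the identification of Lemma \ref{lem-wreath}.

We define $\tilde\Gamma$ by adding three families of relations to the finitely presented group $P^+*P^-*\Pi^+*\Pi^-$, each for both choices of sign. Write $c\mapsto c^\pm$ for the two natural homomorphisms from $\Phi$. The first family is
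\begin{equation}\tag{R1}
[p^\pm,c^\mp]=1\qquad(p\in P_o,\ c\in\Phi).
\end{equation}
It makes $c^\mp_\alpha=p^\pm c^\mp(p^\pm)^{-1}$ independent of the choice of $p\in P$ with $po=\alpha$. The second family is
\begin{equation}\tag{R2}
[c^\mp_o,d^\mp_{\alpha_{i1}}]=1\qquad(c,d\in\Phi,\ 1\leq i\leq r).
\end{equation}
Every ordered pair of distinct points of $A$ is a translate of some $(o,\alpha_{i1})$. So (R1) and (R2) give homomorphisms $\omega^\pm\colon\Phi\wr_AP\to\tilde\Gamma$ that send $p$ to $p^\pm$, and send $c$ placed at $\alpha$ to $c_\alpha^\mp$. The third family is
\begin{equation}\tag{R3}
c^\pm=\omega^\pm(\psi(c))\qquad(c\in\Phi).
\end{equation}
Each family follows from its instances for generators of $P_o$ and $\Phi$, so $\tilde\Gamma$ is finitely presented. All the relations hold in $\Gamma$, so there is a natural surjection $\tilde\Gamma\to\Gamma$.

We claim that if $c\in\Phi$ acts trivially on $T_0$, then $c^+=c^-=1$ in $\tilde\Gamma$. Write $c=p_0\pi_1p_1\cdots\pi_np_n$ with $p_i\in P_o$ and $\pi_i\in\Pi$, and use induction on $n$. The action on the first level shows that $p_0\cdots p_n=1$. If $n\leq1$, then $c$ is conjugate into $\Pi$, which acts faithfully, and so $c=1$.

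Let $n\geq2$. Then $\psi(c)$ lies in $\bigoplus_{A'}\Phi$, and each of its entries acts trivially on $T_0$. Each entry is a product of $n$ elements of $P_o\cup\Pi$. After adjacent factors from $\Pi$ are merged, at most $\lceil n/2\rceil<n$ such factors remain. By induction $\omega^\pm(\psi(c))=1$, and (R3) proves the claim.

By the claim, $\omega^\pm$ descends to $V^\pm=C\wr_AP$. By (R3), the two resulting maps agree on $C^+\times C^-$. Proposition \ref{prop-amalgam} now gives a homomorphism $\Gamma\to\tilde\Gamma$ which is the identity on $P^\pm$ and $\Pi^\pm$. It is inverse to the natural surjection.
\end{proof}

\subsection{Quasi-retracts}
For the converse we follow \cite{SW} and read off a label. Let $Q$ be a finitely generated subgroup of a finitely generated group $\Gamma$. If some Lipschitz map $\Gamma\to Q$ restricts to the identity on $Q$, then $Q$ is a \emph{quasi-retract} of $\Gamma$. In that case $Q$ is finitely presented whenever $\Gamma$ is \cite[Theorem 8]{Alo94}.

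\begin{prop}\label{prop-qr}
Each $Q_j$, embedded by $q\mapsto\tilde q^{\,+}$, is a quasi-retract of $\Gamma$.
\end{prop}

\begin{proof}
An end of $T$ is given by a sign and an infinite sequence in $A'$. Let $\CE$ be the set of ends whose sequence is eventually constant with value $\alpha_{1j}$. If $g\in\Gamma$ and the vertex $v$ is far enough along a given end, then $g$ maps the subtree at $v$ onto the subtree at $gv$. So $g|_v$ is defined, and $(hg)|_v=h|_{gv}\,g|_v$ for $v$ far enough out.

Generate $\Gamma$ by finite symmetric generating sets of $P^\pm$ and of the factors of $\Pi^\pm$. Let $h$ be a generator and let $\eta\in\CE$. By \eqref{eq-expand} there are two possibilities. Either the sections of $h$ along $\eta$ are eventually trivial, or $h=\tilde q^{\,\pm}$ for a generator $q$ of $Q_j$, the element $h$ fixes $\eta$, and these sections all equal $\tilde q$. In both cases $h\eta\in\CE$.

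It follows that the sections of any $g\in\Gamma$ along the end $\alpha_{1j}\alpha_{1j}\cdots$ of $T^+$ are eventually equal to the label of a single element $\rho(g)\in Q_j$. Moreover, for each generator $h$, the element $\rho(hg)\rho(g)^{-1}$ has length at most one. So $\rho$ is Lipschitz for the right-invariant word metrics, and $\rho(\tilde q^{\,+})=q$.
\end{proof}

Together, Propositions \ref{prop-amalgam}--\ref{prop-qr} give the following.

\begin{thm}\label{thm-tree}
The labeled tree group $\Gamma$ of a labeling system is simple, contains $P$, and is $\varpi$-free if $P$ is. Each label group is a quasi-retract of $\Gamma$. The group $\Gamma$ is finitely presented if and only if all the label groups are.
\end{thm}

\section{Finitely presented doubly transitive groups}\label{sec-2trans}

Throughout this section, $H$ is a $\varpi$-free group with solvable word problem and finite generating set $X_H$. We look for a group $G$, a subgroup $B$, and an embedding $G\to G$ that sends all of $G\setminus B$ into a single double coset of $B$.

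To write down relations with this effect, one must already know which elements lie outside $B$. We break this circle by arranging that every question about a word in $G$ reduces to questions about shorter words.

\subsection{A Higman embedding with short queries}
Let $X_m$ be an alphabet with $m$ letters, and let $W_{m,e}$ be the set of words over $X_m^{\pm1}$ enumerated by the program with index $e$.

\begin{prop}\label{prop-higman}
There is a finite alphabet $Y$ such that, from any $m$ and $e$, one can compute a finite set $R\subseteq F(Y)$, a homomorphism $\xi\colon F(X_m)\to[F(Y),F(Y)]$, and an oracle algorithm, with the following properties. Let $S=F(X_m)/M$ be any quotient with $W_{m,e}\subseteq M$, and put
\[
\CG(S)=F(Y)/\ncl{R,\xi(M)}.
\]
\begin{enumerate}[label=(\arabic*)]
\item We have $\xi(W_{m,e})\subseteq\ncl{R}$.
\item The map $\xi$ induces an embedding $S\to\CG(S)$. If $S$ is $\varpi$-free, then so is $\CG(S)$.
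\item Given a word $u$ over $Y$ and an oracle for the word problem of $S$, the algorithm decides whether $u\in\xi(S)$ in $\CG(S)$. If so, it returns a word $v$ with $\xi(v)=u$ in $\CG(S)$. The word $v$ and all oracle queries have length at most $|u|/6$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: groups with solvable word problem.} Let $r_1,r_2,\dots$ be a sequence, computable from $m$ and $e$, which lists $W_{m,e}$ together with the empty word, with repetitions allowed. Put $X^+=X_m\sqcup\{v_1,v_2,v_3\}$ and $w_n=v_1^nv_2v_1^{-n}$, and define
\[
L_{m,e}=\langle X^+\mid v_3\,r_nw_n\,v_3^{-1}=w_n\ \ (n\geq1)\rangle .
\]
The $w_n$ freely generate a subgroup of $F(X_m,v_1,v_2)$ with decidable membership. Killing $X_m$ sends $r_nw_n$ to $w_n$. So the $r_nw_n$ also freely generate a subgroup with decidable membership, and the isomorphism between the two subgroups is computable. Thus $L_{m,e}$ is an HNN extension of a free group, its generators have infinite order, and its word problem is solvable uniformly in $m$ and $e$. Killing $v_1,v_2,v_3$ gives $\langle X_m\mid W_{m,e}\rangle$.

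Apply Lemma \ref{lem-univ} to the family of all the $L_{m,e}$. We obtain a group $L$ and embeddings $\iota_{m,e,\lambda}$. Write $w\mapsto[w]$ for the surjection onto $L$ from the free group $F_3$ of rank three.

\emph{Step 2: a torsion-free finitely presented group.} Let $\sigma$ be the involution exchanging the factors of $L\times L$. By Theorem \ref{thm-OS}, the group $((L\times L)\rtimes\langle\sigma\rangle)\times F_3$ is undistorted in a finitely presented group $K_0$ with solvable word problem. In particular, we can decide whether an element of $K_0$ lies in $L\times L\times F_3$, and if so compute its coordinates.

By Theorem \ref{thm-Rips}, there is a surjection $\pi\colon K_1\to K_0$ with finitely generated kernel, where $K_1$ is torsion-free and hyperbolic. The subgroup $J=\pi^{-1}(1\times1\times F_3)$ is finitely generated and has decidable membership. Hence the double
\[
K=K_1*_J\bar K_1
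\]
is finitely presented and torsion-free, and has solvable word problem. Let $Y_K$ be a finite generating set of $K$, and put $Y=Y_K\sqcup\{t\}$.

Since $\sigma$ commutes with $\pi(J)$, there is a homomorphism $\rho\colon K\to K_0$ with $\rho(k)=\pi(k)$ and $\rho(\bar k)=\sigma\pi(k)\sigma^{-1}$ for $k\in K_1$. By undistortedness there is an integer $\kappa$ such that, whenever $\rho(k)\in L\times L\times F_3$, the first coordinate of $\rho(k)$ has length at most $\kappa|k|$ in $L$. Note that $K$, $Y$ and $\kappa$ do not depend on $m$ or $e$.

\emph{Step 3: a subgroup of $K$.} Now fix $m$ and $e$, and let $\iota=\iota_{m,e,12\kappa}$. Choose, once and for all, a homomorphism $\nu\colon F_3\to K_1$ with $\pi\nu(w)=([w],1,w)$. For $x\in X^+$, compute $\hat x\in F_3$ with $[\hat x]=\iota(x)$, and put $f_x=\nu(\hat x)$. Let
\[
D=\langle f_x:x\in X^+\rangle\leq K_1,\qquad \Delta=\langle D,\bar D\rangle\leq K .
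\]
If $r$ is a relator of $L_{m,e}$, then the element $r(f)$ obtained by substituting $f_x$ for $x$ lies in $J$. Therefore
\begin{equation}\label{eq-double}
r(f)=r(\bar f)\quad\text{in }K.
\end{equation}
The first coordinate of $\rho$, followed by $\iota^{-1}$, is a homomorphism $\varphi\colon\Delta\to L_{m,e}$. It satisfies
\begin{equation}\label{eq-phi}
\varphi(f_x)=x,\qquad\varphi(\bar f_x)=1,\qquad|\varphi(k)|\leq|k|_K/12\quad(k\in\Delta).
\end{equation}

We check that membership in $\Delta$ is decidable, uniformly in $m$ and $e$. An element $k\in K_1$ lies in $D$ exactly when $\pi(k)$ has the form $([w],1,w)$ with $w\in\langle\hat x:x\in X^+\rangle$ and $k=\nu(w)$. It lies in $DJ$ exactly when $\pi(k)\in\iota(L_{m,e})\times1\times F_3$. Both conditions are decidable, the second by the length estimate of Lemma \ref{lem-univ}.

Since $D\cap J=\bar D\cap J$, every element of $\Delta$ lies in $D\cap J$ or has a reduced form with syllables in $D$ and $\bar D$. Given $k\in K\setminus J$, compute a reduced form. If its first syllable is not in $DJ$ or $\bar DJ$, then $k\notin\Delta$. Otherwise we find an element of $D$ or $\bar D$ whose product with $k$ has fewer syllables. Repeating this, we reach an element of $J$, which we test for membership in $D$. For $k\in\Delta$, a shortest word for $\varphi(k)$ can then be found by a search.

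\emph{Step 4: the presentation.} This step is Higman's rope trick \cite{Hig61}. For $x\in X^+$ put $\xi(x)=[t,f_x]$, where $f_x$ is written as a word over $Y_K$. Let $R$ consist of the defining relators of $K$ and the words
\[
[\xi(x),y],\qquad[t,\bar f_x],\qquad\xi(v_1),\ \xi(v_2),\ \xi(v_3)\qquad(x\in X^+,\ y\in Y_K).
\]
Let $r$ be a relator of $L_{m,e}$. Modulo $R$, conjugation by $t$ sends $r(f)$ to $\xi(r)\,r(f)$ and fixes $r(\bar f)$. By \eqref{eq-double}, we get $\xi(r)=1$. Since each $\xi(v_i)$ is trivial, this proves (1).

Let $\varphi_S\colon\Delta\to S$ be $\varphi$ followed by the quotient map $L_{m,e}\to S$ that kills the $v_i$. Consider the HNN extension
\[
\langle\, S\times K,\ t\mid t(1,k)t^{-1}=(\varphi_S(k),k)\ \ (k\in\Delta)\,\rangle .
\]
It suffices to impose these relations for $k=f_x$ and $k=\bar f_x$. Eliminating the generators $x=[t,f_x]$ of $S$ then yields the presentation of $\CG(S)$. This proves (2).

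\emph{Step 5: the algorithm.} We apply Britton's lemma to $u$. Each syllable between stable letters is stored as a pair $(v,k)$, where $v$ is a word over $X_m$, $k$ is a word over $Y_K$, and $|v|\leq|k|/12$. Initially every $v$ is empty. For $k\in\Delta$ we write $\varphi_S(k)$ as a word of length at most $|k|/12$, using \eqref{eq-phi}. The two reductions are
\begin{align*}
t(v,k)t^{-1}&\longrightarrow(\varphi_S(k),k)&&\text{if }k\in\Delta\text{ and }v=1\text{ in }S,\\
t^{-1}(v,k)t&\longrightarrow(1,k)&&\text{if }k\in\Delta\text{ and }v=\varphi_S(k)\text{ in }S.
\end{align*}
Both preserve the inequality $|v|\leq|k|/12$, and so does the concatenation of adjacent syllables. The total length of the words $k$ never exceeds $|u|$, so all queries have length at most $|u|/6$. When no reduction applies, $u$ lies in $\xi(S)$ exactly when no stable letter remains and the one remaining syllable $(v,k)$ has $k=1$ in $K$. In that case we return $v$.
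\end{proof}

\subsection{Merging double cosets}
Let $G$ be a quotient of $F(Y)$ and let $B\leq G$. Let $I$ be a set of positive integers, and let $(g_n)_{n\in I}$ be words over $Y$ with $|g_n|\leq n$. In $\hat G=G*F(a,b,c)$, put $b_n=a^nba^{-n}$ and
\[
\Lambda=\langle\, B,\ b_n,\ g_nb_nc^{-1}\ \ (n\in I)\,\rangle .
\]
We define
\[
\CS(G)=\langle\,\hat G,\ z\mid[z,\Lambda]=1\,\rangle\times H,\qquad B'=z\hat Gz^{-1}\leq\CS(G).
\]
The group $\CS(G)$ is generated by $X=Y\sqcup\{a,b,c,z\}\sqcup X_H$. It contains $\hat G$ and $H$, and it is $\varpi$-free if $G$ is. By Britton's lemma, $\hat G\cap B'=\Lambda$.

\begin{lem}\label{lem-merge}
Suppose that $g_n\notin B$ for all $n\in I$.
\begin{enumerate}[label=(\arabic*)]
\item We have $G\cap B'=B$, and $g_n\in B'cB'$ for all $n\in I$.
\item We have $c\notin B'$, and $c^{-1}gc\notin B'$ for all $g\in G\setminus\{1\}$.
\item Suppose that $g_n$ and $g_{n'}$, with $n\neq n'$, represent the same element $g$. Put $d=b_nb_{n'}^{-1}$. Then $d$ and $gdg^{-1}$ lie in $B'$. On the other hand, $hd^kh^{-1}\notin B'$ for all $k\geq1$ and all $h\in G\setminus(B\cup Bg)$.
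\item There is an algorithm that decides whether a word $v$ over $X$ is trivial in $\CS(G)$, and whether it lies in $B'$. It consults $I$ and the words $g_n$, and it asks whether certain words of length at most $3|v|$ are trivial in $G$ or lie in $B$. It does not otherwise depend on $G$ or $B$.
\end{enumerate}
\end{lem}

\begin{proof}
We describe $\Lambda$ by a folded graph. Its vertices are the pairs $(\omega,i)$, where $\omega\in(B\backslash G)\sqcup\{*\}$ and $i\geq0$. Define partial maps, acting on the right, by
\begin{gather*}
(Bh,0)\cdot g=(Bhg,0)\quad(g\in G),\qquad(\omega,i)\cdot a=(\omega,i+1),\qquad(B,0)\cdot c=(*,0),\\
(B,n)\cdot b=(B,n),\qquad(Bg_n,n)\cdot b=(*,n)\qquad(n\in I).
\end{gather*}
Because $Bg_n\neq B$, these maps are well defined and injective. Inverse letters act by the inverse partial maps. Call a word in $G\cup\{a,b,c\}^{\pm1}$ \emph{closed} if it can be applied to $(B,0)$ letter by letter and returns to $(B,0)$.

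The generators of $\Lambda$ are closed words. Conversely, the map given by $(Bh,i)\mapsto\Lambda ha^i$ and $(*,i)\mapsto\Lambda ca^i$ carries each partial map to right multiplication on $\Lambda\backslash\hat G$. So every closed word represents an element of $\Lambda$. A closed word remains closed when we cancel adjacent inverse letters, multiply adjacent letters from $G$, or delete the letter $1\in G$. Therefore an element of $\hat G$ lies in $\Lambda$ if and only if its free product normal form is closed.

This gives $G\cap\Lambda=B$. Together with the identity $g_n=(g_nb_nc^{-1})\,c\,b_n^{-1}$, it proves (1). The word $c$ is not closed, and $c^{-1}$ cannot be applied to $(B,0)$, which proves (2). In (3), the words $d$ and $gdg^{-1}$ are closed. The normal form of $hd^kh^{-1}$ begins with $ha^nb$, and $b$ is undefined at $(Bh,n)$.

For (4), first take a word of length $\ell$ in the generators of $\hat G$. Its normal form can be computed with queries of length at most $\ell$. While applying the normal form to $(B,0)$, we stay at heights $i\leq\ell$. We record the current coset by a word of length at most $2\ell$, made of at most one $g_n$ followed by letters of the input. Comparing this coset with $B$, or with $Bg_n$ for some $n\leq\ell$, is a query of length at most $3\ell$. This decides membership in $\Lambda$.

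The $H$-coordinate of $v$ is handled by the word problem of $H$. For the other coordinate, we apply Britton's lemma to $v$ and to $z^{-1}vz$, noting that $v\in B'$ if and only if $z^{-1}vz\in\hat G$. Each reduction merely deletes two letters $z^{\pm1}$. So only words of length at most $|v|$ are ever tested in $\hat G$.
\end{proof}

\subsection{A self-embedding}
We now feed each of the last two constructions into the other. Put $m=|X|$ and identify $X$ with $X_m$.

\begin{prop}\label{prop-fixed}
There are an index $e$, with associated data $R$ and $\xi$ from Proposition \ref{prop-higman}, and a sequence $(g_n)_{n\in I}$ as above, with the following properties. Let $\theta\colon F(Y)\to F(Y)$ be the restriction of $\xi$, and put
\[
G=\langle Y\mid\theta^i(R)\ \ (i\geq0)\rangle,\qquad B=\langle\,\xi(zyz^{-1}):y\in Y\cup\{a,b,c\}\,\rangle\leq G .
\]
\begin{enumerate}[label=(\arabic*)]
\item The group $G$ is $\varpi$-free.
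\item The $g_n$ are exactly the words that represent elements of $G\setminus B$.
\item The map $\xi$ induces an embedding $\CS(G)\to G$, which sends $B'$ onto $B$.
\end{enumerate}
\end{prop}

\begin{proof}
To begin with, let $e$ be arbitrary. Put
\[
G_j=\langle Y\mid\theta^i(R)\ \ (0\leq i<j)\rangle .
\]
Thus $G_0=F(Y)$, and $G$ is the direct limit of the $G_j$. Let $B_j\leq G_j$ be generated by the same finite set of words as $B$.

\emph{Step 1: the programs.} We define programs $\CA_0,\CA_1,\dots$ which may consult a sequence $(g_n)_{n\in I}$. On input $u$, the program $\CA_j$ attempts to say whether $u=1$ in $G_j$ and whether $u\in B_j$. On the empty word, every $\CA_j$ immediately answers yes to both questions.

The program $\CA_0$ is the usual algorithm for a finitely generated subgroup of a free group. The program $\CA_{j+1}$ runs the algorithm of Proposition \ref{prop-higman}(3) on $u$. If this returns no word $v$, both answers are no. Otherwise $\CA_{j+1}$ reports whether $v=1$ and whether $v\in B'$. These two questions, and all the oracle queries, are passed to the algorithm of Lemma \ref{lem-merge}(4), whose own queries are passed to $\CA_j$.

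Thus $\CA_{j+1}$ depends on $j$ only through its calls to $\CA_j$, and these concern words of length at most $|u|/2$. We make no claim yet that the programs halt or are correct.

\emph{Step 2: the sequence and the index.} We define $I$ and the $g_n$ by recursion on $n$. Call a word $u$ \emph{ready at time $n$} if $|u|\leq n$ and each of the programs $\CA_0,\dots,\CA_{|u|}$, on input $u$,
\begin{itemize}
\item halts within $n$ steps,
\item consults $I$ and the sequence only at indices smaller than $n$, and
\item answers that $u$ does not lie in the subgroup.
\end{itemize}
If some word that has not yet been listed is ready at time $n$, we put $n$ into $I$ and let $g_n$ be the first such word in the shortlex order. Otherwise $n\notin I$. This is computable from $e$ and $n$.

Let $W(e)$ be the set consisting of the following words over $X$:
\begin{itemize}
\item the words over $X_H$ that are trivial in $H$, and the commutators of the letters of $X_H$ with all other letters;
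\item the words $[z,w]$, where $w\in F(Y)$ is one of the given generators of $B$;
\item the words $[z,b_n]$ and $[z,g_nb_nc^{-1}]$ for $n\in I$.
\end{itemize}
This set can be enumerated uniformly in $e$. By the recursion theorem, we may fix $e$ with $W_{m,e}=W(e)$.

For this $e$, the group $\CS(G_j)$, formed with $B_j$, has the presentation
\[
\CS(G_j)=\langle X\mid W_{m,e},\ \theta^i(R)\ \ (0\leq i<j)\rangle .
\]
By Proposition \ref{prop-higman}(1), it follows that
\begin{equation}\label{eq-stage}
\CG(\CS(G_j))=G_{j+1},\qquad\text{and in the same way}\qquad\CG(\CS(G))=G .
\end{equation}
Proposition \ref{prop-higman}(2) now gives (3). It also shows, by induction, that every $G_j$ is $\varpi$-free. This gives (1).

\emph{Step 3: correctness.} We prove by induction on $j$ that
\begin{itemize}
\item[(a$_j$)] the program $\CA_j$ halts on every input and is correct for the pair $(G_j,B_j)$;
\item[(b$_j$)] $g_n\notin B_j$ for all $n\in I$.
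\end{itemize}
Statement (a$_0$) is clear. Statements (a$_j$) and (b$_j$) imply (a$_{j+1}$), by Lemma \ref{lem-merge}(4), Proposition \ref{prop-higman} and \eqref{eq-stage}. It remains to deduce (b$_j$) from (a$_0$), \dots, (a$_j$).

We first observe that $\CA_i$ and $\CA_{|u|}$ give the same answers on $u$ whenever $|u|\leq i\leq j$. This follows by induction on $|u|$, and it is clear for the empty word. For any other $u$, the two programs differ only in that one calls $\CA_{i-1}$ and the other calls $\CA_{|u|-1}$. The calls concern words $u'$ with $|u'|\leq|u|-1$. On such a word, both subroutines agree with $\CA_{|u'|}$.

Now let $u=g_n$. By the definition of readiness, each $\CA_i$ with $i\leq|u|$ answers that $u$ is not in the subgroup. If $j\leq|u|$, this includes $\CA_j$. If $j>|u|$, then $\CA_j$ gives the same answer by the observation. In either case (a$_j$) shows that $u\notin B_j$. This completes the induction.

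\emph{Step 4: the limit.} A word lies in $B$ if and only if it lies in some $B_j$. So no $g_n$ lies in $B$. Conversely, let $u\notin B$. By (a$_j$), every $\CA_j$ halts on $u$ and answers that it is not in the subgroup. Hence $u$ is ready at all sufficiently large times. Only finitely many words precede $u$ in the shortlex order, so $u$ is eventually listed. This proves (2).
\end{proof}

\subsection{The mapping torus}

\begin{thm}\label{thm-2trans}
There is a finitely presented group $E=N\rtimes\langle\tau\rangle$, with $\tau$ of infinite order, that acts faithfully on an infinite set $\Omega$ and has the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The group $N$ is $\varpi$-free and doubly transitive on $\Omega$.
\item The element $\tau$ fixes a point $o$. The stabilizer $N_o$ is perfect and contains a copy of $H$. It is the ascending union of the groups $\tau^{-j}B\tau^j$, for $j\geq0$, where $B$ is finitely generated.
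\item For any three distinct points of $\Omega$, the orbit of the third under the stabilizer in $N$ of the first two is infinite.
\end{enumerate}
\end{thm}

\begin{proof}
We keep the notation of Proposition \ref{prop-fixed}. The endomorphism of $G$ induced by $\theta$ is the inclusion $G\to\CS(G)$ followed by $\xi$, so it is injective. It is not surjective, since its image misses $\xi(c)$. By Lemma \ref{lem-merge}(1),
\begin{equation}\label{eq-theta}
\theta^{-1}(B)=B,\qquad\theta(G\setminus B)\subseteq B\,\xi(c)\,B .
\end{equation}
Define
\[
E=\langle\,Y,\tau\mid R,\ \ \tau y\tau^{-1}=\theta(y)\ \ (y\in Y)\,\rangle .
\]
The relations $\theta^i(R)$ hold in $E$. So this finitely presented group is the ascending HNN extension of $G$ along $\theta$. Put
\[
N=\bigcup_{j\geq0}\tau^{-j}G\tau^j,\qquad N_o=\bigcup_{j\geq0}\tau^{-j}B\tau^j,\qquad E_o=N_o\rtimes\langle\tau\rangle .
\]
Then $E=N\rtimes\langle\tau\rangle$, and $E_o\cap G=B$ by \eqref{eq-theta}. Let $\Omega=E_o\backslash E$, with $g$ acting as right multiplication by $g^{-1}$, and let $o$ be the trivial coset. The group $N$ is transitive, and the stabilizer of $o$ in $N$ is $N_o$.

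The group $N$ is $\varpi$-free because $G$ is. We have $N\neq N_o$, since $\xi(c)\notin B$. A power of $\tau$ conjugates any two elements of $N\setminus N_o$ into $\theta(G\setminus B)$. So by \eqref{eq-theta} they lie in the same double coset of $N_o$. This proves (1).

Since $\xi$ takes values in the commutator subgroup, we have $B\leq[G,G]$. In $\CS(G)$ the letter $z$ centralizes $B$, and so
\[
B=zBz^{-1}\leq z[G,G]z^{-1}\leq[B',B'] .
\]
Applying $\xi$ gives $\theta(B)\leq[B,B]$. Hence $N_o$ is perfect. The group $B\cong\hat G$ contains a copy of $G$, which in turn contains $\xi(H)$. This proves (2).

For (3), we translate by $N$ and then by a power of $\tau$. We may then assume that the three points are $o$, $E_o\theta(g)$ and $E_o\theta(h)$, with $g\in G\setminus B$ and $h\in G\setminus(B\cup Bg)$. Infinitely many words represent $g$, and all of them occur among the $g_n$. Let $d$ be as in Lemma \ref{lem-merge}(3). Then $\xi(d)\in N$ fixes the first two points, and no positive power of it fixes the third.

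It remains to prove faithfulness. Suppose that the kernel of the action meets $N$ nontrivially. Then it contains $\xi(c)^{-1}\theta(g)\xi(c)$ for some $g\in G\setminus\{1\}$. This element would lie in $E_o\cap G=B$, contradicting Lemma \ref{lem-merge}(2). So the kernel meets $N$ trivially, and therefore centralizes $N$. If it were nontrivial, it would contain an element $g\tau^j$ with $g\in G$ and $j>0$. Then $g\theta^j(G)g^{-1}=G$, which is impossible because $\theta$ is not surjective. Finally, $\Omega$ is infinite because the infinite group $E$ acts faithfully on it.
\end{proof}

\section{Embeddings into simple groups}\label{sec-main}

The point stabilizer in $E$ maps onto $\BZ$, so it is not generated by perfect subgroups. In this section we repair this and complete the proof.

\subsection{Perfect point stabilizers}
We use a torsion-free group that permutes several copies of $\Omega$. A braid group would do this, but its pure braids would act trivially. The following group acts faithfully.

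\begin{lem}\label{lem-bieb}
For some $k\geq2$ there is a finitely presented, perfect, torsion-free subgroup $Q\leq\BZ^k\rtimes\Sym(k)$ with the following properties. No index in $\{1,\dots,k\}$ is fixed by all of $Q$, and $Q\cap\BZ^k$ projects onto a finite index subgroup of $\BZ^2$ in every pair of coordinates.
\end{lem}

\begin{proof}
Every finite group is the quotient of a torsion-free group by a finitely generated free abelian normal subgroup \cite{AK57}. Write $\Alt(5)=Q_0/Z_0$ in this way, and put $Q=[Q_0,Q_0]$. Since $[Q,Q]$ maps onto $\Alt(5)$, the group $Q_0/[Q,Q]$ is a quotient of $Z_0$, and so is abelian. Hence $Q$ is perfect. It is an extension of $\Alt(5)$ with kernel $Z=Q\cap Z_0\cong\BZ^d$, so it is finitely presented.

If $Z$ were central, then $Q=[Q,Q]$ would be finite by Schur's theorem. This is impossible for a nontrivial torsion-free group. So $\Alt(5)$ acts faithfully on $Z$. In particular $d\geq2$, and no nontrivial element acts as a scalar.

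We choose a basis $\lambda_1,\dots,\lambda_d$ of $\Hom(Z,\BQ)$ inductively. At each step we avoid the span of the earlier vectors, the lines through their translates, and the eigenspaces of the nontrivial elements of $\Alt(5)$. These are finitely many proper subspaces. The $k=60d$ translates of the $\lambda_i$ are then pairwise linearly independent. After scaling, the $\lambda_i$ define an embedding $Z\to\BZ^d$.

Composing with the Kaloujnine--Krasner embedding gives
\[
Q\longrightarrow Z\wr\Alt(5)\longrightarrow\BZ^d\wr\Alt(5)\leq\BZ^k\rtimes\Sym(k),
\]
where the wreath products are taken over the regular action. Every index is moved by $Q$. On $Z$, the $k$ coordinates are the translates of the $\lambda_i$, which proves the last assertion.
\end{proof}

\begin{prop}\label{prop-system}
Let $H$ be a finitely generated $\varpi$-free group with solvable word problem. Then there is a labeling system in which $P$ is $\varpi$-free, the group $P_o$ contains a copy of $H$, and all label groups are finitely presented.
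\end{prop}

\begin{proof}
Take $E=N\rtimes\langle\tau\rangle$ and $\Omega$ from Theorem \ref{thm-2trans}, and $Q$ from Lemma \ref{lem-bieb}. Identify $\BZ$ with $\langle\tau\rangle$, and put
\[
P=N^k\rtimes Q\leq E^k\rtimes\Sym(k),\qquad A=\Omega^k .
\]
The product action of $P$ on $A$ is faithful and transitive. By Lemma \ref{lem-free}, the group $P$ is $\varpi$-free. Its finite index subgroup $P\cap E^k$ projects onto a finite index subgroup of every pair of factors. So $P$ is finitely presented by Theorem \ref{thm-VSP}. Writing $o$ also for the point $(o,\dots,o)$, we have $P_o=N_o^k\rtimes Q$, and this group contains $H$.

We check (L1). By double transitivity, the $N_o^k$-orbit of a point of $A$ is determined by the set of coordinates in which it differs from $o$. So there are finitely many orbits. The subgroup $N_o$ is maximal in $N$ and is not normal, so its conjugates generate $N$. Hence the conjugates of $P_o$ generate $P$.

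Next we check (L2). For each coordinate, some element of $Q\cap\BZ^k$ is nonzero in that coordinate. By Theorem \ref{thm-2trans}(2), the groups $Q$ and $B^k$ therefore generate $P_o$, so $P_o$ is finitely generated. In the quotient of $P_o$ by the normal closure of $Q$, each factor $N_o$ has the same image as some other factor, with which it commutes. This image is abelian, and hence trivial because $N_o$ is perfect. So the conjugates of $Q$ generate $P_o$, and finitely many of them suffice. We take these as the label groups.

Finally we check (L3). Since $\Omega$ is infinite, we can choose any prescribed finite number of points in each $P_o$-orbit on $A'$ in such a way that all their coordinates different from $o$ are pairwise distinct. Let $\gamma\neq\gamma'$ be two of the chosen points. There is a coordinate $i$ with $\gamma'_i\notin\{o,\gamma_i\}$. By parts (1) and (3) of Theorem \ref{thm-2trans}, the stabilizer of $o$ and $\gamma_i$ in the $i$-th factor $N$ has an infinite orbit through $\gamma'_i$. This stabilizer is contained in $P_o\cap P_\gamma$.
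\end{proof}

\subsection{The embedding theorem}

\begin{thm}\label{thm-main}
Let $H$ be a finitely generated group with solvable word problem. Then $H$ embeds in an infinite finitely presented simple group $\Gamma$ such that, for every prime $p$, the group $\Gamma$ has an element of order $p$ only if $H$ does. If $H$ is finitely presented and perfect, we can also arrange that $H$ is a quasi-retract of $\Gamma$.
\end{thm}

\begin{proof}
Let $\varpi$ be the set of primes that are not orders of elements of $H$. Apply Theorem \ref{thm-tree} to the labeling system given by Proposition \ref{prop-system}.

If $H$ is finitely presented and perfect, we first add its copy in $P_o$ to the list of label groups. The verification of (L3) works for any finite number of label groups, so Theorem \ref{thm-tree} still applies.
\end{proof}

A finitely presented simple group has solvable word problem, and so do its finitely generated subgroups \cite[Chapter IV]{LS77}. We therefore obtain the following characterization.

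\begin{cor}\label{cor-tf}
A finitely generated group embeds in a finitely presented torsion-free simple group if and only if it is torsion-free and has solvable word problem.
\end{cor}

\begin{cor}\label{cor-primes}
A set of primes is the set of prime orders of elements of some infinite finitely presented simple group if and only if it is recursively enumerable.
\end{cor}

\begin{proof}
In a group with solvable word problem, one can enumerate the primes $p$ for which some word $u\neq1$ satisfies $u^p=1$. This proves necessity.

For the empty set, apply Theorem \ref{thm-main} to $H=\BZ$. Otherwise, list the given set computably as $p_1,p_2,\dots$, with repetitions allowed. Apply Lemma \ref{lem-univ} to the groups $\BZ\times\BZ/p_i\BZ$, each generated by $(1,0)$ and $(1,1)$. The resulting finitely generated group has solvable word problem, and the prime orders of its elements are exactly the $p_i$. Now apply Theorem \ref{thm-main} to this group.
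\end{proof}

\end{document}
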